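\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hei}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathcal{P}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Rearrangement on complex hyperbolic space]{A rearrangement inequality behind the sharp constants on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Riesz rearrangement inequality on complex hyperbolic space, with all cases of equality, for every negative power of $\cosh d$. It follows for every completely monotone function of the distance $d$, however slowly it decays. The sharp Hardy-Littlewood-Sobolev inequality on the Heisenberg group is the large volume limit of this inequality, and the isoperimetric inequality is its short range limit. The proof, which uses both limiting cases, is a descent in the exponent. It also yields sharp, conformally invariant multilinear inequalities on the Heisenberg group, and shows that balls maximize the Hilbert-Schmidt norm of localization operators.
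\end{abstract}

\maketitle

\section{Introduction}

The Riesz rearrangement inequality on $\R^N$ states that
\begin{equation}\label{eq:riesz}
\iint f(x)\,K(|x-y|)\,g(y)\,dx\,dy\le\iint f^*(x)\,K(|x-y|)\,g^*(y)\,dx\,dy
\end{equation}
for non-negative $f,g$ and non-negative, decreasing $K$. It is the starting point of Lieb's determination \cite{Li} of the sharp Hardy-Littlewood-Sobolev (HLS) constant. It also holds on spheres and on real hyperbolic spaces \cite{BaTa,Be1}, where it is proved by reflections in hyperplanes.

The Heisenberg group $\Hei^n$ has no such reflections. Frank and Lieb \cite{FrLi} nevertheless found the sharp HLS constant on $\Hei^n$, for all exponents, by a second variation argument. They observed that the level sets of the optimizer are not balls for the homogeneous norm, and that the behavior of the HLS functional under rearrangement is unclear. One would like to know whether their theorem is an instance of some rearrangement inequality.

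We show that it is, provided one rearranges in the complex hyperbolic space $X$ whose boundary at infinity is $\Hei^n\cup\{\infty\}$. A non-negative function on the boundary determines a large star-shaped subset of $X$. Its $L^p$ norm gives the volume of the set, the HLS functional gives the interaction energy, and the optimizers correspond to geodesic balls.

The space $X$ has no reflections in real hypersurfaces either, and even its isoperimetric problem (the Gromov-Ros conjecture) was solved only recently, by Kalaj \cite{Ka}. Consequences of isoperimetry in $X$ had been anticipated. See \cite{LiSu} for the P\'olya-Szeg\H o inequality and \cite{Xi} for Chiti's comparison theorem for Hopf-symmetric sets. To our knowledge, \eqref{eq:riesz} has not been known on $X$ even for $K(d)=d^{-\lambda}$.

By the methods of Talenti \cite{Ta} and Bandle \cite{Ba}, isoperimetry gives \eqref{eq:riesz} for superpositions of heat kernels. These decay at least like $e^{-(n+1)d}$, up to a linear factor. The kernels $d^{-\lambda}$, and all kernels that produce HLS inequalities at infinity, decay more slowly and are not of this type. They are the main subject of this paper.

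We use the kernels $k_\alpha=(\cosh d)^{-2\alpha}$. A classical identity from the theory of the Berezin transform (see, e.g., \cite{AhFlRu}) says that a shifted Laplacian maps $k_\alpha$ to a positive multiple of $k_{\alpha+1}$. Thus one can try to pass from $\alpha+1$ to $\alpha$ by a maximum principle. This succeeds for $\alpha>(n+1)/2$. For smaller $\alpha$ a boundary term at infinity appears, and we show that the Frank-Lieb inequality with $\lambda=4\alpha$ gives it the right sign. The level set comparisons that we use are those of Talenti and Chiti \cite{Ch}. Their application to functions on the disc with prescribed boundary norm is in the spirit of Kulikov \cite{Ku}.

The result has two limitations. First, we fall short of \eqref{eq:riesz} on $X$ for \emph{arbitrary} decreasing $K$, which we leave as an open problem. Second, the theorems of \cite{FrLi} and \cite{Ka} are inputs to our argument. We obtain a common generalization of them, but not a new proof of either.

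\section{Main result}

Let $n\ge1$ and $m:=n+1$. We realize $X$ as the unit ball of $\C^m$, with the metric of holomorphic sectional curvature $-4$. Its distance is given by
$$
\cosh d(z,w)=\frac{|1-z\cdot\overline w|}{\sqrt{(1-|z|^2)(1-|w|^2)}}\,.
$$
We use the invariant measure $d\mu=m!\,\pi^{-m}(1-|z|^2)^{-m-1}dz$ and write $|A|=\mu(A)$. A geodesic ball of radius $r$ then has volume $\sinh^{2m}r$. A point $z=|z|\zeta$ will often be described by $\zeta\in\Sph^{2n+1}$ and by the volume $V=V(z)$ of the centered ball that has $z$ on its boundary. In these coordinates
\begin{equation}\label{eq:coord}
d\mu=d\sigma(\zeta)\,dV\,,\qquad 1-|z|^2=(1+V^{1/m})^{-1}\,,
\end{equation}
where $\sigma$ is the uniform probability measure on the sphere. Radial functions are regarded as functions of $V$.

Let $f\ge0$ vanish at infinity, in the sense that $|\{f>t\}|<\infty$ for all $t>0$. We denote by $f^\#$ its non-increasing rearrangement on $(0,\infty)$ and put $f^*(z):=f^\#(V(z))$. Likewise, $A^*$ is the centered ball with $|A^*|=|A|$. Finally,
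$$
k_\alpha(z,w):=\big(\cosh d(z,w)\big)^{-2\alpha}\,.
$$
Our main result is

\begin{theorem}\label{main}
Let $\alpha>0$. Then for any $f,g\ge0$ on $X$ that vanish at infinity
\begin{equation}\label{eq:main}
\iint f(z)\,k_\alpha(z,w)\,g(w)\,d\mu(z)\,d\mu(w)\le\iint f^*(z)\,k_\alpha(z,w)\,g^*(w)\,d\mu(z)\,d\mu(w)\,.
\end{equation}
If the right side is finite and non-zero, equality holds if and only if $f=f^*\circ\gamma$ and $g=g^*\circ\gamma$ a.e.\ for some isometry $\gamma$ of $X$.
\end{theorem}

\begin{corollary}\label{cm}
Theorem \ref{main}, including the cases of equality, remains true with $k_\alpha$ replaced by $K(d(z,w))$, where $K$ is any non-constant, completely monotone function on $(0,\infty)$. In particular, it holds for $d^{-\lambda}$ and $e^{-\lambda d}$ for all $\lambda>0$.
\end{corollary}

Here is another consequence. Let $e_z$ be the normalized reproducing kernel at $z$ in the Hilbert space of holomorphic functions with kernel $(1-z\cdot\overline w)^{-\alpha}$. The localization operator $L_A=\int_A|e_z\rangle\langle e_z|\,d\mu(z)$ satisfies $\operatorname{Tr}L_A^2=\int_A\int_Ak_\alpha\,d\mu\,d\mu$. Hence, for every $\alpha>0$, geodesic balls are the only sets of given volume that maximize its Hilbert-Schmidt norm. For Bergman spaces in one complex dimension this was shown by Nicola and Riccardi \cite{NiRi}.

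\subsection*{Multilinear inequalities on the sphere}
For $z\in X$ and $\zeta\in\Sph^{2n+1}$ let
$$
\PP(z,\zeta):=\frac{1-|z|^2}{|1-z\cdot\overline\zeta|^2}\,,\qquad
P_\alpha g(z):=\int\PP(z,\zeta)^\alpha g(\zeta)\,d\sigma(\zeta)\,,\qquad\phi_\alpha:=P_\alpha1\,.
$$
Norms on the sphere are taken with respect to $\sigma$.

\begin{theorem}\label{multi}
Let $\alpha_1,\dots,\alpha_N\in(0,m)$ satisfy $\sum_j\min\{\alpha_j,m-\alpha_j\}>m$. Put $p_j:=m/(m-\alpha_j)$ and
$$
\mathcal W(\zeta_1,\dots,\zeta_N):=\int_X\prod_{j=1}^N\PP(z,\zeta_j)^{\alpha_j}\,d\mu(z)\,.
$$
Then for any $g_j\in L^{p_j}(\Sph^{2n+1})$
\begin{equation}\label{eq:multi}
\left|\int\mathcal W(\zeta_1,\dots,\zeta_N)\prod_{j=1}^N g_j(\zeta_j)\,d\sigma(\zeta_j)\right|
\le\left(\int_X\prod_{j=1}^N\phi_{\alpha_j}\,d\mu\right)\prod_{j=1}^N\|g_j\|_{p_j}\,.
\end{equation}
The constant is finite. If no $g_j$ vanishes identically, equality holds if and only if $g_j=b_j\,\PP(a,\cdot)^{m-\alpha_j}$ for some $b_j\in\C$ and a common point $a\in X$.
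\end{theorem}

The Cayley transform \cite[App.~A]{FrLi} turns \eqref{eq:multi} into a sharp inequality on $\Hei^n$. Its optimizers are multiples of $((1+|z|^2)^2+t^2)^{-(m-\alpha_j)}$, up to a common translation and dilation. On real hyperbolic space the analogue of $\mathcal W$ for $N=3$ is a constant times a product of powers of the three distances, and the analogue of \eqref{eq:multi} is the trilinear case of Beckner's inequality \cite{Be2}. On the complex sphere $\mathcal W$ may also depend on Cartan's angular invariant, and we make no claim about the pure product kernel.

\subsection*{The limiting cases}
We now state the two theorems on which the proof relies. Surface area is normalized with the same factor as $\mu$. A sphere enclosing volume $V$ then has area
$$
I(V):=2m\,V^{1-1/(2m)}(1+V^{1/m})^{1/2}\,.
$$

\smallskip
\noindent\textbf{Theorem A} (Kalaj \cite{Ka}). \emph{Any bounded open set $\Omega\subset X$ with smooth boundary has surface area at least $I(|\Omega|)$.}

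\smallskip
\noindent\textbf{Theorem B} (Frank and Lieb \cite[Thm.~2.2]{FrLi}, with $\lambda=4\alpha$). \emph{Let $0<\alpha<m/2$ and $T_\alpha g(\zeta):=\int|1-\zeta\cdot\overline\eta|^{-2\alpha}g(\eta)\,d\sigma(\eta)$. Then}
$$
\|T_\alpha g\|_{m/\alpha}\le c_\alpha\|g\|_{m/(m-\alpha)}\,,\qquad
c_\alpha:=T_\alpha1=\frac{\Gamma(m)\,\Gamma(m-2\alpha)}{\Gamma^2(m-\alpha)}\,.
$$

Theorem A is the limit $\alpha\to\infty$ of \eqref{eq:main}, since $\int_\Omega\int_{X\setminus\Omega}k_\alpha$ is asymptotically proportional to the area of $\partial\Omega$. Theorem B is the limit of large sets. To see this, let $0<\alpha<m/2$ and $p=m/(m-\alpha)$. For continuous $g\ge0$ on the sphere consider
$$
A_\epsilon(g):=\{(\zeta,V):\ V<g(\zeta)^p/\epsilon\}\,,
$$
whose rearrangement is $A_\epsilon(\|g\|_p)$. We use \eqref{eq:coord} and the bound
\begin{equation}\label{eq:half}
|1-r\omega|\ge\tfrac12|1-\omega|\qquad(0\le r\le1,\ \omega\in\C,\ |\omega|\le1)\,.
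\end{equation}
After rescaling $V$ by $\epsilon$, dominated convergence gives
$$
\lim_{\epsilon\to0}\epsilon^{2/p}\int_{A_\epsilon(g)}\int_{A_\epsilon(h)}k_\alpha\,d\mu\,d\mu=p^2\int h\,T_\alpha g\,d\sigma\,.
$$
Thus replacing $g$ by the constant $\|g\|_p$, which increases the HLS functional, is symmetric decreasing rearrangement in $X$ as seen from infinity.

\section{Integrable kernels}\label{sec:int}

We begin with the case $\alpha>m$, which contains the mechanism of the proof in its simplest form. Put $\kappa_\alpha:=4\alpha(m-\alpha)$. On functions of $x=\sinh^2d(z,w)$ the Laplace-Beltrami operator acts as
$$
\Delta=4x(1+x)\,\partial_x^2+4\big(m+(m+1)x\big)\,\partial_x\,.
$$
Applying this to $(1+x)^{-\alpha}$ gives the first of the identities
\begin{equation}\label{eq:rec}
(-\Delta-\kappa_\alpha)\,k_\alpha(\cdot,w)=4\alpha^2\,k_{\alpha+1}(\cdot,w)\,,\qquad(-\Delta-\kappa_\alpha)\,\PP(\cdot,\zeta)^\alpha=0\,.
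\end{equation}
The second follows on dividing by $(1-|w|^2)^\alpha$ and letting $w\to\zeta$.

Call a function on $[0,\infty)$ \emph{admissible} if it is $C^1$, vanishes at $0$, and is $C^2$ on $(0,\infty)$ outside a locally finite set. Differential inequalities for such functions are understood outside that set. The next lemma is Talenti's argument.

\begin{lemma}\label{talenti}
Let $u>0$ be real analytic on $X$ and tend to $0$ at infinity. Assume that $-\Delta u=\kappa u+h$, where $\kappa\in\R$ and $h\ge0$ tends to $0$ at infinity. Then $U(V):=\int_0^Vu^\#$ is admissible, $U'(0)=\max u$, and
\begin{equation}\label{eq:talenti}
-I(V)^2\,U''(V)-\kappa\,U(V)\le\int_0^Vh^\#\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $u$ is analytic and not constant, its level sets have measure zero. Hence $\nu(t):=|\{u>t\}|$ is continuous and strictly decreasing on $(0,\max u]$, and $u^\#$ is its inverse. An analytic function has only finitely many critical values on a compact set \cite{SoSo}. Therefore the critical values of $u$ can accumulate only at $0$.

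Let $t$ be a regular value, $V=\nu(t)$ and $\Sigma=\{u=t\}$. Near $t$ the function $\nu$ is smooth, with $-\nu'(t)=\int_\Sigma|\nabla u|^{-1}>0$. Thus $U$ is admissible and $U''(V)=1/\nu'(t)$. Theorem A, the Schwarz inequality and the divergence theorem give
$$
I(V)^2\le\int_\Sigma|\nabla u|^{-1}\int_\Sigma|\nabla u|=-\nu'(t)\int_{\{u>t\}}(\kappa u+h)\,d\mu\,.
$$
The last integral is at most $\kappa U(V)+\int_0^Vh^\#$, which proves \eqref{eq:talenti}.
\end{proof}

For a smooth radial function $v$, monotone or not, $W(V):=\int_0^Vv$ satisfies, by the divergence theorem,
\begin{equation}\label{eq:radial}
-I(V)^2\,W''(V)=\int_0^V(-\Delta v)\,.
\end{equation}

Now fix a set $A\subset X$ with $0<|A|<\infty$ and define
$$
u_\alpha(z):=\int_Ak_\alpha(z,w)\,d\mu(w)\,,\qquad v_\alpha(z):=\int_{A^*}k_\alpha(z,w)\,d\mu(w)\,.
$$
These functions tend to $0$ at infinity by dominated convergence. They are real analytic, because $|1-z\cdot\overline w|^{-2\alpha}$ extends holomorphically in $(z,\overline z)$ with bounds that are locally uniform in $z$ and uniform in $w$. Our object of study is
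$$
D_\alpha(V):=\int_0^V\big(u_\alpha^\#-v_\alpha\big)\,.
$$
Since $\int_0^Vu_\alpha^\#=\sup_{|B|=V}\int_Bu_\alpha\,d\mu$, inequality \eqref{eq:main} for $f=\chi_A$ and all characteristic functions $g$ is equivalent to $D_\alpha\le0$. By \eqref{eq:rec}, Lemma \ref{talenti} and \eqref{eq:radial}, $D_\alpha$ is admissible and, for every $\alpha>0$,
\begin{equation}\label{eq:D}
-I^2D_\alpha''-\kappa_\alpha D_\alpha\le4\alpha^2D_{\alpha+1}\,.
\end{equation}

\begin{proposition}\label{integrable}
If $\alpha>m$, then $D_\alpha\le0$.
\end{proposition}

\begin{proof}
By \eqref{eq:coord},
$$
M_\alpha:=\int_Xk_\alpha(z,w)\,d\mu(w)=\frac{m!\,\Gamma(\alpha-m)}{\Gamma(\alpha)}\,,
$$
so that $4\alpha^2M_{\alpha+1}=|\kappa_\alpha|M_\alpha$. Both $u_\alpha$ and $v_\alpha$ have integral $M_\alpha|A|$. Hence $D_\alpha$ vanishes at $0$ and at $\infty$. Let $\delta_\alpha:=M_\alpha^{-1}\sup D_\alpha\ge0$.

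We claim that $\delta_\alpha\le\delta_{\alpha+1}$. If not, $D_\alpha$ has a positive maximum at some $V_0\in(0,\infty)$. Since $\kappa_\alpha<0$, \eqref{eq:D} shows that near $V_0$
$$
I^2D_\alpha''\ge|\kappa_\alpha|\,\big(D_\alpha-M_\alpha\delta_{\alpha+1}\big)>0\,.
$$
Then $D_\alpha'$ is strictly increasing near $V_0$, which is impossible at a maximum.

It remains to show that $\delta_\alpha\to0$ as $\alpha\to\infty$. We have $0\le u_\alpha\le M_\alpha$, and therefore $M_\alpha^{-1}\int_0^Vu_\alpha^\#\le\min\{V,|A|\}=\int_0^V\chi_{A^*}$. Consequently
$$
\delta_\alpha\le\big\|M_\alpha^{-1}v_\alpha-\chi_{A^*}\big\|_{L^1(X)}\,.
$$
As $\alpha\to\infty$ we have $M_\alpha\sim m!\,\alpha^{-m}$, while the integral of $k_\alpha$ over $\{d>\epsilon\}$ decays exponentially. Hence $M_\alpha^{-1}v_\alpha\to\chi_{A^*}$ off $\partial A^*$. These functions are non-negative and have the same integral, so they converge in $L^1$.
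\end{proof}

\section{The Poisson transform}\label{sec:poisson}

For $\alpha<m$ the number $\kappa_\alpha$ is positive, and we need a different form of the maximum principle. Let $\Phi_\alpha(V):=\int_0^V\phi_\alpha$. This function is positive for $V>0$, and by \eqref{eq:rec} and \eqref{eq:radial}
\begin{equation}\label{eq:Phi}
-I^2\Phi_\alpha''=\kappa_\alpha\Phi_\alpha\,.
\end{equation}
In particular, $\phi_\alpha$ is strictly decreasing if $0<\alpha<m$.

\begin{lemma}\label{wronski}
Let $\alpha>0$ and let $D$ be admissible with $-I^2D''-\kappa_\alpha D\le0$. Then $D'\Phi_\alpha-D\Phi_\alpha'$ vanishes at $0$ and is non-decreasing. Consequently, $D/\Phi_\alpha$ is non-decreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
The function in question is continuous and vanishes at $0$. By \eqref{eq:Phi} its derivative is $\Phi_\alpha(D''+\kappa_\alpha I^{-2}D)\ge0$.
\end{proof}

Thus $D$ is controlled by its behavior at infinity. The following bound is where Theorem B enters. Sharp norm inequalities for Poisson transforms on the Euclidean ball go back to \cite{HaWaYa}.

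\begin{proposition}\label{poisson}
Let $0<\alpha<m$ and $p=m/(m-\alpha)$. Then for any $0\le g\in L^p(\Sph^{2n+1})$ and any set $A\subset X$ of finite measure
\begin{equation}\label{eq:poisson}
\int_AP_\alpha g\,d\mu\le\|g\|_p\,\Phi_\alpha(|A|)\,.
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $g\not\equiv0$ is continuous and that $\alpha\ne m/2$. Put $\beta:=\min\{\alpha,m-\alpha\}$. By Lemma \ref{boundary}, $P_\alpha g=(1-|z|^2)^\beta F$ with $F$ continuous on the closed ball. Lemma \ref{talenti} applies with $h=0$, and Lemma \ref{wronski} then shows that
$$
R(V):=\Phi_\alpha(V)^{-1}\int_0^V(P_\alpha g)^\#
$$
is non-decreasing. By Lemmas \ref{boundary} and \ref{tail},
$$
\lim_{V\to\infty}R(V)=
\begin{cases}
c_\alpha^{-1}\,\|T_\alpha g\|_{m/\alpha}&\text{if }\alpha<m/2\,,\\
\|g\|_{m/(m-\alpha)}&\text{if }\alpha>m/2\,.
\end{cases}
$$
In both cases the limit is at most $\|g\|_p$, in the first by Theorem B. This gives \eqref{eq:poisson}.

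To remove the extra assumptions we may take $A$ bounded, by monotone convergence. Then both sides of \eqref{eq:poisson} are continuous in $\alpha$ for continuous $g$, and continuous in $g\in L^p$ for fixed $\alpha$.
\end{proof}

\section{Proof of the main theorems}

\subsection{The inequality}
By the layer cake representation, it suffices to prove \eqref{eq:main} for characteristic functions, that is, to prove $D_\alpha\le0$. By monotone convergence we may assume that $A$ is bounded.

\emph{Step 1.} For $\alpha>m$ the assertion is Proposition \ref{integrable}. We descend in unit steps. If $D_{\alpha+1}\le0$, then $D_\alpha/\Phi_\alpha$ is non-decreasing, by \eqref{eq:D} and Lemma \ref{wronski}. To conclude that $D_\alpha\le0$ it is therefore enough to verify
\begin{equation}\label{eq:goal}
\limsup_{V\to\infty}D_\alpha(V)/\Phi_\alpha(V)\le0\,.
\end{equation}
Since $A$ is bounded, we can write $u_\alpha=(1-|z|^2)^\alpha F_A$, where
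$$
F_A(z):=\int_A\frac{(1-|w|^2)^\alpha}{|1-z\cdot\overline w|^{2\alpha}}\,d\mu(w)
$$
is continuous on the closed ball. Similarly, $v_\alpha=(1-|z|^2)^\alpha F_{A^*}$.

\emph{Step 2.} Let $m/2<\alpha\le m$. Then $u_\alpha\le CV^{-1/2}$ by \eqref{eq:coord}, and so $D_\alpha(V)\le2CV^{1/2}$. On the other hand, $\phi_\alpha\ge c\,(1-|z|^2)^{m-\alpha}$ with $c>0$. This follows from Lemma \ref{boundary} if $\alpha<m$, and from $\phi_m\equiv1$ if $\alpha=m$. Hence $\Phi_\alpha(V)\ge c'V^{\alpha/m}$ for large $V$, and \eqref{eq:goal} holds.

We now have the inequality for all $\alpha>m/2$. It extends to $\alpha=m/2$ because, for bounded sets, both sides of \eqref{eq:main} are continuous in $\alpha$.

\emph{Step 3.} Let $0<\alpha<m/2$. On the sphere we have $F_A(\zeta)=\int_A\PP(w,\zeta)^\alpha\,d\mu(w)$. In particular, $F_{A^*}$ is constant there, and averaging over $\zeta$ shows that its value is $\Phi_\alpha(|A|)$. By Lemmas \ref{boundary} and \ref{tail}, as $V\to\infty$,
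$$
V^{\alpha/m}u_\alpha^\#(V)\to\|F_A\|_{m/\alpha}\,,\quad
V^{\alpha/m}v_\alpha(V)\to\Phi_\alpha(|A|)\,,\quad
V^{\alpha/m}\phi_\alpha(V)\to c_\alpha\,.
$$
Since $\alpha/m<1$, integration gives
\begin{equation}\label{eq:limit}
\lim_{V\to\infty}\frac{D_\alpha(V)}{\Phi_\alpha(V)}=\frac{\|F_A\|_{m/\alpha}-\Phi_\alpha(|A|)}{c_\alpha}\,.
\end{equation}
This is the boundary term mentioned in the introduction. For any $0\le g\in L^p$, where $p=m/(m-\alpha)$, Fubini's theorem and Proposition \ref{poisson} yield
$$
\int F_A\,g\,d\sigma=\int_AP_\alpha g\,d\mu\le\|g\|_p\,\Phi_\alpha(|A|)\,.
$$
The exponent dual to $p$ is $m/\alpha$, so the right side of \eqref{eq:limit} is non-positive. Thus \eqref{eq:goal} holds, and \eqref{eq:main} is proved for all $\alpha>0$.

\subsection{The cases of equality}
Applied to $A^*$, the inequality says that $\int_0^Vv_\alpha^\#\le\int_0^Vv_\alpha$. The opposite inequality is trivial, so $v_\alpha=v_\alpha^\#$. Being analytic and not constant, $v_\alpha$ is strictly decreasing.

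Suppose that equality holds for $f=\chi_A$ and $g=\chi_B$, where $A$ and $B$ have finite, positive measure and need not be bounded. Then $D_\alpha$ vanishes at $V_0:=|B|$. Since $D_\alpha\le0$, also $D_\alpha'(V_0)=0$. We know that $D_{\alpha+1}\le0$, so Lemma \ref{wronski} applies to $D_\alpha$. The non-decreasing function $D_\alpha'\Phi_\alpha-D_\alpha\Phi_\alpha'$ vanishes at $0$ and at $V_0$, and hence in between. Therefore $D_\alpha/\Phi_\alpha$ is constant on $(0,V_0]$, and this constant is zero.

In particular $D_\alpha'(0)=0$. If $a$ is a maximum point of $u_\alpha$, this means that
$$
\int_Ak_\alpha(a,w)\,d\mu(w)=\int_{A^*}k_\alpha(0,w)\,d\mu(w)\,.
$$
As $k_\alpha$ is a strictly decreasing function of the distance, $A$ is a ball about $a$, up to a null set. Then $u_\alpha$ is a strictly decreasing function of $d(a,\cdot)$. Since $B$ maximizes $\int_Bu_\alpha\,d\mu$ for given volume, it too is a ball about $a$.

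Now let $f$ and $g$ give equality in \eqref{eq:main} with a finite, non-zero value. Then the sets $\{f>s\}$ and $\{g>t\}$ give equality for almost every $(s,t)\in(0,\|f\|_\infty)\times(0,\|g\|_\infty)$, and so they are concentric balls. By Fubini's theorem the center is the same for almost all $s$ and $t$. Hence $f=f^*\circ\gamma$ and $g=g^*\circ\gamma$ for any isometry $\gamma$ that maps this center to $0$. The converse is clear, and the proof of Theorem \ref{main} is complete. \qed

\subsection{Proof of Corollary \ref{cm}}
Put $L=\log\cosh d$, so that $k_\alpha=e^{-2\alpha L}$. The inverse function $d=b(L)$ is positive for $L>0$, and
$$
b'(L)=(1-e^{-2L})^{-1/2}=\sum_{j\ge0}\binom{2j}{j}4^{-j}e^{-2jL}
$$
is completely monotone. Hence $K\circ b$ is completely monotone, and by Bernstein's theorem (see \cite[XIII.4]{Fe} for both facts)
$$
K(d)=\int_{[0,\infty)}(\cosh d)^{-2\alpha}\,d\rho(\alpha)\qquad(d>0)
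$$
with a non-negative measure $\rho$. An atom at $0$ contributes equally to both sides of the inequality, so the inequality follows by integrating \eqref{eq:main}.

Since $K$ is not constant, $\rho((0,\infty))>0$. Equality with a finite, non-zero value therefore forces equality in \eqref{eq:main}, with a finite, non-zero value, for some $\alpha>0$. \qed

\subsection{Proof of Theorem \ref{multi}}
Write $\phi_j=\phi_{\alpha_j}$ and $\Phi_j=\Phi_{\alpha_j}$. By Lemma \ref{boundary}, $\phi_\alpha\le CV^{-\min\{\alpha,m-\alpha\}/m}$ if $\alpha\neq m/2$. For $\alpha=m/2$ we have $\phi_{m/2}\le\phi_{m/2-\epsilon}$ by \eqref{eq:Phi} and Sturm comparison, or by \cite[1.4.10]{Ru} up to a constant. Hence the constant in \eqref{eq:multi} is finite.

Assume first that $g_j\ge0$ and $\|g_j\|_{p_j}=1$, and put $w_j:=P_{\alpha_j}g_j$. The left side of \eqref{eq:multi} equals $\int_X\prod_jw_j\,d\mu$. By the layer cake representation,
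\begin{equation}\label{eq:hl}
\int_X\prod_jw_j\,d\mu=\int_{(0,\infty)^N}\Big|\bigcap_j\{w_j>t_j\}\Big|\,dt\le\int_0^\infty\prod_jw_j^\#\,dV\,.
\end{equation}
Proposition \ref{poisson} says that $W_j(V):=\int_0^Vw_j^\#\le\Phi_j(V)$. For any continuous, non-increasing $h$ that tends to $0$ at infinity, this implies
\begin{equation}\label{eq:hardy}
\int_0^\infty w_j^\#\,h\,dV=\int_0^\infty W_j\,d(-h)\le\int_0^\infty\Phi_j\,d(-h)=\int_0^\infty\phi_j\,h\,dV\,.
\end{equation}
We may thus replace the $w_j^\#$ in \eqref{eq:hl} by $\phi_j$, one at a time and in any order. This proves \eqref{eq:multi}. For complex $g_j$ we pass to $|g_j|$.

Suppose that equality holds, and fix $j$. If $w_j^\#$ is replaced last, then $h=\prod_{i\ne j}\phi_i$ is strictly decreasing, and equality in \eqref{eq:hardy} forces $W_j\equiv\Phi_j$. Hence $\sup w_j=\phi_j(0)=1$.

Since $\int\PP(z,\zeta)^m\,d\sigma(\zeta)=1$, H\"older's inequality gives $|P_{\alpha_j}g|\le\|g\|_{p_j}$ for every $g$. Approximating $g_j$ by continuous functions, we see that $w_j$ tends to $0$ at infinity. It therefore attains the value $1$ at some point $a_j$. Equality in H\"older's inequality at that point means that $g_j=\PP(a_j,\cdot)^{m-\alpha_j}$.

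For this $g_j$, the function $w_j$ is the translate of $\phi_j$ centered at $a_j$. This follows from the transformation rule $\PP(\gamma z,\gamma\zeta)=\PP(z,\zeta)\,\PP(\gamma0,\gamma\zeta)$ for automorphisms $\gamma$ of the ball, and from $\gamma_*\sigma=\PP(\gamma0,\cdot)^m\sigma$; see \cite[Chs.~2, 3]{Ru}. If all $a_j$ coincide we thus have equality. If two of them differ, the intersection in \eqref{eq:hl} is empty when all $t_j$ are close to $1$, and \eqref{eq:hl} is strict.

Finally, since $\mathcal W>0$, equality for complex $g_j$ requires each of them to have constant phase. \qed

\appendix

\section{Behavior at infinity}

We prove the two elementary facts used in Sections \ref{sec:poisson} and 5.

\begin{lemma}\label{boundary}
Let $g$ be continuous on $\Sph^{2n+1}$, let $0<\alpha<m$ with $\alpha\ne m/2$, and put $\beta=\min\{\alpha,m-\alpha\}$. Then $F:=(1-|z|^2)^{-\beta}P_\alpha g$ extends continuously to the closed ball. Its boundary values are $T_\alpha g$ if $\alpha<m/2$, and $c_\beta\,g$ if $\alpha>m/2$.
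\end{lemma}

\begin{proof}
Let $\alpha<m/2$ and $z=r\,Ue_1$ with $U$ unitary. Then
$$
F(z)=\int|1-r\overline{\eta_1}|^{-2\alpha}g(U\eta)\,d\sigma(\eta)\,.
$$
By \eqref{eq:half} and the integrability of $|1-\eta_1|^{-2\alpha}$, this is continuous in $(r,U)\in[0,1]\times U(m)$. The claim follows.

Let $\alpha>m/2$. Since $\kappa_\alpha=\kappa_\beta$, the functions $\phi_\alpha$ and $\phi_\beta$ are smooth radial solutions of the same equation. Both equal $1$ at the origin, so they coincide. By the first case, $(1-|z|^2)^{-\beta}\phi_\alpha\to c_\beta$ as $|z|\to1$.

Consider the probability density $\PP(z,\cdot)^\alpha/\phi_\alpha(z)$. As $z$ tends to a point $\zeta$ of the sphere, this density is $O((1-|z|^2)^{\alpha-\beta})$ outside any fixed neighborhood of $\zeta$. Hence $P_\alpha g(z)/\phi_\alpha(z)\to g(\zeta)$.
\end{proof}

\begin{lemma}\label{tail}
Let $0<\beta<m$ and $u=(1-|z|^2)^\beta F$, where $F\ge0$ is continuous on the closed ball. Then
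$$
\lim_{V\to\infty}V^{\beta/m}u^\#(V)=\|F\|_{L^{m/\beta}(\Sph^{2n+1})}\,.
$$
\end{lemma}

\begin{proof}
In the coordinates \eqref{eq:coord} substitute $V=t^{-m/\beta}s$. For fixed $(\zeta,s)$ we have $u/t\to s^{-\beta/m}F(\zeta)$ as $t\to0$. Moreover, $u>t$ implies $s\le(\max F)^{m/\beta}$. By dominated convergence,
$$
\lim_{t\to0}t^{m/\beta}\,|\{u>t\}|=\int F^{m/\beta}\,d\sigma\,.
$$
The assertion follows by inverting this relation.
\end{proof}

\end{document}
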